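\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\BE}{\widetilde{\operatorname{Ric}}_\infty}
\newcommand{\BEq}{\widetilde{\operatorname{Ric}}_q}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\CD}{\operatorname{CD}}
\newcommand{\vol}{\mathrm{vol}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Dimension and rectifiability]{Dimension and Rectifiability under a
Lower Bound on the Bakry-\'Emery-Ricci Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

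\begin{abstract}
The $\RCD(K,\infty)$ condition is the synthetic form of a lower bound on the
Bakry-\'Emery tensor. We show that every $\RCD(K,\infty)$ space has constant
dimension, possibly infinite. When the dimension is finite, we show that the
space is rectifiable and that its measure-preserving isometries form a Lie
group. We obtain a compactness and structure theorem for weighted
$n$-manifolds with Bakry-\'Emery tensor bounded below, without any bound on the
weights. No volume doubling is assumed.
\end{abstract}
\maketitle

\section{Introduction}

The structure theory of spaces with Ricci curvature bounded below, as developed
by Cheeger and Colding \cite{CC}, rests on the Bishop-Gromov inequality and the
splitting theorem. In this paper we show that its main measure-theoretic
conclusions hold in a setting where both of these fail.

Let $(M,g)$ be a complete connected $n$-dimensional Riemannian manifold with a
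measure $\phi\, d\vol_M$, where $\phi$ is smooth and positive. Put
\begin{equation}
\BE = \Ric - \Hess(\ln\phi), \qquad
\BEq = \BE - \frac1q\, d\ln\phi\otimes d\ln\phi .
\end{equation}
A lower bound on $\BEq$, with $q$ finite, gives volume comparison in dimension
$n+q$ and hence precompactness. Lott \cite[Section 6]{Lott} pointed out that a
lower bound on $\BE$ gives neither such a comparison nor a splitting principle.
He also asked for a synthetic notion of a lower Ricci bound, and named
$\BE \ge Kg$ as one of the conditions that it might extend. That extension is
the $\CD(K,\infty)$ condition of Lott-Villani \cite{LV} and Sturm \cite{Sturm},
which is the $K$-convexity of entropy on Wasserstein space. A $\CD(K,\infty)$
space whose Sobolev space $W^{1,2}$ is a Hilbert space is called an
$\RCD(K,\infty)$ space \cite{AGS1,AGMR}. These spaces include the weighted
manifolds with $\BE\ge Kg$ and their limits.

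Much is known about the smaller class of $\RCD(K,N)$ spaces with $N<\infty$,
which corresponds to $\BEq$. They are rectifiable by Mondino-Naber \cite{MN},
and the measure is absolutely continuous in charts \cite{DMR,GP,KM}. Constancy
of the dimension was proved by Colding-Naber \cite{CN} for Ricci limit spaces
and by Bru\`e-Semola \cite{BS} in general. For $\BE$ there is a comparison
theory and a theory of limit spaces when $\ln\phi$ or its gradient is bounded
\cite{Jaramillo,WZ,WW}. All of this work uses volume doubling. As far as we
know, both constancy of the dimension and rectifiability have been open for
$N=\infty$.

Throughout the paper, $(X,d,m)$ is an $\RCD(K,\infty)$ space. It is complete
and separable, and $m$ has full support and is finite on bounded sets. We do
not assume that $X$ is locally compact. A Lipschitz map $u:X\to\R^k$ has a Gram
matrix
\begin{equation}
G(u) = \big(\langle\nabla u_i,\nabla u_j\rangle\big)_{i,j=1}^k ,
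\end{equation}
defined almost everywhere. Let $D_k$ be the smallest Borel set, up to null
sets, that contains $\{\det G(u)>0\}$ for every such $u$, and put $D_0=X$. The
\emph{local dimension} at $x$ is $\sup\{k : x\in D_k\}$. This is the local
dimension of the tangent module of \cite{Gigli}.

Our first result has no further hypothesis on $X$.

\begin{theorem}\label{theorem1}
The local dimension of an $\RCD(K,\infty)$ space is almost everywhere equal to
a constant $\dim(X)\in\{0,1,2,\ldots,\infty\}$.
\end{theorem}

The dimension does not control the masses of individual balls. We show that it
does control how far heat travels on average. Let $p_t(x,y)$ be the heat kernel
and put $\mu_t=p_t\; m\otimes m$. Put
\begin{equation}
a(t) = 2\int_0^t e^{2Ks}\,ds, \qquad \ell(t)=\int_0^t a(s)^{-\frac12}\,ds .
\end{equation}
Then $\ell(t)^2=2t\,(1+O(t))$ as $t\to0$.

\begin{theorem}\label{theorem2}
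1. If $\dim(X)=n<\infty$ then for all $t,\delta>0$ and $\eta\in W^{1,2}$,
\begin{equation}\label{upper}
\left(\int \min(d(x,y),\delta)^2\,\eta(x)^2\,d\mu_t\right)^{\frac12}
\le \sqrt n\;\ell(t)\,\big(\|\eta\|_2+\delta\,\|\nabla\eta\|_2\big).
\end{equation}
2. In any dimension, for all $\delta>0$ and all nonzero $\eta\in L^2$,
\begin{equation}\label{lower}
\limsup_{t\to0}\frac1{2t}\int \min(d(x,y),\delta)^2\,\eta(x)^2\,d\mu_t
\ \ge\ \dim(X)\,\|\eta\|_2^2 .
\end{equation}
3. If $K>0$ and $m(X)=1$ then
$\int\!\!\int d(x,y)^2\,dm\,dm\le \frac{\pi^2}{4K}\dim(X)$.
\end{theorem}

\noindent
{\bf Remark : } Part 3 is a mean-square version of Myers' theorem. Round
spheres of large dimension show that the constant $\pi^2/4$ cannot be lowered.
\medskip

Using Theorems \ref{theorem1} and \ref{theorem2}, we obtain the structure
theorem. Let $\cH^n$ denote Hausdorff measure and let $\cL^n$ denote Lebesgue
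measure.

\begin{theorem}\label{theorem3}
1. Suppose that $\dim(X)=n<\infty$.\\
a. For each $\epsilon>0$, $X$ is covered up to a null set by countably many
Borel sets, each $(1+\epsilon)$-biLipschitz to a subset of $\R^n$.\\
b. There are a countably $n$-rectifiable set $Y\subset X$ and a function
$\theta:Y\to(0,\infty)$ such that $m=\theta\,\cH^n|_Y$.\\
c. For almost every $x$, the spaces $(X,r^{-1}d,\theta(x)^{-1}r^{-n}m,x)$
converge as $r\to0$ to $(\R^n,|\cdot|,\cL^n,0)$, in the pointed measured Gromov
topology of \cite{GMS}.\\
2. If $\dim(X)=\infty$ then every subset of finite Hausdorff dimension is
$m$-null.
\end{theorem}

In particular, if one subset of positive measure has finite Hausdorff dimension
then the whole space is rectifiable in the sense of part 1.

We next consider limits. The Gromov-Prokhorov topology on metric probability
spaces is that of weak convergence of the measures, after isometric embedding
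into a common space \cite{GPW}.

\begin{theorem}\label{theorem4}
1. The dimension of $\RCD(K,\infty)$ spaces is lower semicontinuous under
pointed measured Gromov convergence.\\
2. Given $n,D<\infty$, the $\RCD(K,\infty)$ spaces with $m(X)=1$,
$\dim(X)\le n$ and $\int\!\!\int d^2\,dm\,dm\le D^2$ form a compact set in the
Gromov-Prokhorov topology. If $K>0$ then the last condition can be omitted.
\end{theorem}

Thus a sequence of weighted $n$-manifolds with total mass one, $\BE\ge Kg$ and
bounded diameter has a subsequence that converges to a rectifiable space of
some constant dimension $k\le n$. If $K>0$ then no diameter bound is needed.

Finally, we consider symmetries. The next result is due to \cite{CC,CN} for
Ricci limit spaces and to \cite{GS,Sosa} for $N<\infty$.

\begin{theorem}\label{theorem5}
If $\dim(X)<\infty$ then the group of measure-preserving isometries of $X$,
with the topology of pointwise convergence, is a Lie group.
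\end{theorem}

The strategy of proving constancy through invariance under flows is that of
\cite{BS}, and we start from a commutator identity of Ambrosio-Trevisan
\cite{AT}. The new point is that such a flow almost preserves the heat kernel,
with an error that is independent of both the scale and the dimension (Lemma
\ref{kernel}). The dimension can then be read off from the heat kernel in a way
that is stable under such errors (Lemma \ref{detect}). Theorem \ref{theorem2}
comes from tracing a directional gradient bound for the heat kernel, a device
that Bamler \cite{Bamler1} used for Ricci flows. His compactness theorem for
super Ricci flows \cite{Bamler2} is a close antecedent of the precompactness in
Theorem \ref{theorem4}.2. For $N<\infty$, Theorem \ref{theorem4}.1 is due to
Kitabeppu \cite{Kitabeppu}.

Theorems \ref{theorem1}-\ref{theorem5} are proved in order in Sections
\ref{S2}-\ref{S6}. Section \ref{S7} contains examples and remarks.

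\section{Proof of Theorem \ref{theorem1}}\label{S2}

We first list the facts about $X$ that we use. It is a length space, and
Lipschitz functions with bounded support are dense in $W^{1,2}$.
\medskip

\noindent
(a) \cite{AGS1,AGMR} The heat semigroup $P_t=e^{t\Delta}$ is given at every
point by $P_tf(x)=\int f\,d\nu_{t,x}$, where $\nu_{t,x}=p_t(x,\cdot)\,m$ is a
probability measure. The measure $\mu_t$ is symmetric and both of its marginals
are $m$.
\medskip

\noindent
(b) \cite{AGS1,AGS2,AGMR} If $f$ is bounded and Borel then $P_tf$ is Lipschitz
with constant at most $a(t)^{-1/2}\sup|f|$, and almost everywhere
\begin{equation}\label{reverse}
a(t)\,|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2 .
\end{equation}
If $f$ is bounded and Lipschitz then at every point
\begin{align}
P_t(f^2)-(P_tf)^2 &\le e^{-2Kt}a(t)\,P_t(|\nabla f|^2), \label{poincare}\\
(\lip P_tf)^2&\le e^{-2Kt}\,P_t(|\nabla f|^2), \label{gradient}
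\end{align}
where $\lip$ is the pointwise Lipschitz constant. (These are usually stated for
square-integrable $f$, and extend by cutting off.)
\medskip

\noindent
(c) \cite{Li} Wang's Harnack inequality holds. In particular, for a Borel set
$B$,
\begin{equation}\label{harnack}
\nu_{t,x}(B)\ \ge\ \nu_{t,y}(B)^2\; e^{-d(x,y)^2/a(t)} .
\end{equation}

\noindent
(d) \cite{Savare}, \cite[Section 3.3]{Gigli} Let $\cT$ be the algebra of
bounded Lipschitz functions $h$ in the domain of $\Delta$ with
$\Delta h\in W^{1,2}\cap L^\infty$. It is preserved by $P_t$ and is dense in
$W^{1,2}$. Every element of $L^2\cap L^\infty$ is an $L^2$-limit of uniformly
bounded elements of $\cT$. Each $h\in\cT$ has a Hessian, whose Hilbert-Schmidt
norm satisfies $\int|\Hess h|^2\le\int((\Delta h)^2-K|\nabla h|^2)$. For
$u,v\in\cT$ we have $\langle\nabla u,\nabla v\rangle\in W^{1,2}$ and
\begin{equation}\label{leibniz}
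d\langle\nabla u,\nabla v\rangle
=\Hess u(\nabla v,\cdot)+\Hess v(\nabla u,\cdot).
\end{equation}

\noindent
(e) \cite{AT} If $h\in\cT$ then $\nabla h$ has a regular Lagrangian flow
$\{F_\tau\}_{\tau\in\R}$. This is a Borel family of maps of $X$ whose
trajectories have bounded speed, with $(F_\tau)_*m\le e^{C|\tau|}m$ for
$C=\|\Delta h\|_\infty$. For $f\in W^{1,2}$, the curve
$\tau\mapsto f\circ F_\tau$ is $C^1$ in $L^2$, with derivative
$\langle\nabla h,\nabla f\rangle\circ F_\tau$. Negative times give the flow of
$-\nabla h$, and the uniqueness results of \cite[Section 8]{AT} give
$F_{\tau+\tau'}=F_\tau\circ F_{\tau'}$ almost everywhere. Hence the density
$J_\tau$ of $(F_\tau)_*m$ lies between $e^{-C|\tau|}$ and $e^{C|\tau|}$.
\medskip

The letter $C$ will denote constants that may change from line to line. They
are always independent of $t$ and $\tau$.

\begin{lemma}\label{kernel}
Let $F_\tau$ be the flow of $\nabla h$, with $h\in\cT$. Put
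\begin{equation}
e_{t,\tau}(x)=\int_X\big|p_t(F_\tau x,F_\tau y)-p_t(x,y)\big|\,dm(y).
\end{equation}
Then $\|e_{t,\tau}\|_2\le C\tau$ for all $t,\tau\in(0,1]$.
\end{lemma}

\begin{proof}
Fix $t$ and consider the continuous bilinear form on $L^2$ given by
\[
Q(\rho,\sigma)=\int_X\big(\rho\,\langle\nabla h,\nabla P_t\sigma\rangle
+\sigma\,\langle\nabla h,\nabla P_t\rho\rangle\big)\,dm .
\]
We first show that it has a kernel in $L^2(\mu_t)$ whose norm is bounded
independently of $t$.

Take $\rho,\sigma\in\cT$ and put $u=P_s\rho$, $v=P_{t-s}\sigma$. From
(\ref{leibniz}) and integration by parts,
\[
2\int\Hess h(\nabla u,\nabla v)=\int\big(\Delta h\,\langle\nabla u,\nabla
v\rangle-\Delta u\,\langle\nabla h,\nabla v\rangle
-\Delta v\,\langle\nabla h,\nabla u\rangle\big).
\]
Therefore
\begin{align*}
\frac{d}{ds}\int u\,\langle\nabla h,\nabla v\rangle
&=\int\big(\Delta u\,\langle\nabla h,\nabla v\rangle
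+\Delta v\,\langle\nabla h,\nabla u\rangle+u\,\Delta h\,\Delta v\big)\\
&=-\int\big(2\Hess h(\nabla u,\nabla v)
+u\,\langle\nabla\Delta h,\nabla v\rangle\big).
\end{align*}
Integrating over $s\in[0,t]$, and integrating by parts in the term at $s=t$,
gives
\begin{equation}\label{commutator}
Q(\rho,\sigma)=\int_0^t\!\!\int_X\big(2\Hess h(\nabla u,\nabla v)
+u\,\langle\nabla\Delta h,\nabla v\rangle\big)\,dm\,ds
-\int_X\sigma\,\Delta h\,P_t\rho\,dm .
\end{equation}

Now let $\Phi=\sum_i\rho_i\otimes\sigma_i$ be a finite sum with
$\rho_i,\sigma_i\in\cT$, and define $u_i,v_i$ as above. Put
\[
N_s^2=\sum_{i,j}P_s(\rho_i\rho_j)\,P_{t-s}(\sigma_i\sigma_j).
\]
By the symmetry of $P_s$, we have $\|N_s\|_2=\|\Phi\|_{L^2(\mu_t)}$. Apply
(\ref{reverse}) and Jensen's inequality to linear combinations of the $\rho_i$.
This shows that the matrices $(a(s)\langle\nabla u_i,\nabla u_j\rangle)$ and
$(u_iu_j)$ are almost everywhere bounded above by $(P_s(\rho_i\rho_j))$. The
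same holds for the $v_i$, with $t-s$ in place of $s$. Since $\Tr(AB)$ is
monotone in each of two nonnegative matrices $A$ and $B$, we obtain
\begin{equation}\label{tensor}
\Big|\sum_i\nabla u_i\otimes\nabla v_i\Big|^2\le\frac{N_s^2}{a(s)\,a(t-s)},
\qquad
\Big|\sum_iu_i\nabla v_i\Big|^2\le\frac{N_s^2}{a(t-s)},
\end{equation}
where the first norm is the Hilbert-Schmidt norm. From (\ref{commutator}),
$|\sum_iQ(\rho_i,\sigma_i)|$ is then at most $\|\Phi\|_{L^2(\mu_t)}$ times
\[
2\,\|\Hess h\|_2\int_0^t\frac{ds}{\sqrt{a(s)\,a(t-s)}}
+\ell(t)\,\|\nabla\Delta h\|_2+\|\Delta h\|_2 .
\]
As $\int_0^t(s(t-s))^{-1/2}ds=\pi$, this is bounded for $t\le1$. The Riesz
representation theorem gives a Borel function $\kappa$ with
$\|\kappa\|_{L^2(\mu_t)}\le C$ and
\begin{equation}\label{riesz}
Q(\rho,\sigma)=\int\kappa(x,y)\,\rho(x)\,\sigma(y)\,d\mu_t .
\end{equation}
By approximation, (\ref{riesz}) holds for all $\rho,\sigma\in L^2\cap L^\infty$.

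For $\rho\in L^1\cap L^\infty$, define $\rho_\tau$ by
$\rho_\tau m=(F_\tau)_*(\rho m)$. These functions are bounded in
$L^1\cap L^\infty$ for $\tau\in[0,1]$. By (e), for each $f\in L^2$,
\[
\frac{d}{d\tau}\int f\,P_{t/2}\rho_\tau\,dm
=\int\rho_\tau\,\langle\nabla h,\nabla P_{t/2}f\rangle\,dm .
\]
In particular $\tau\mapsto P_{t/2}\rho_\tau$ is a Lipschitz curve in $L^2$.
Given also $\sigma\in L^1\cap L^\infty$, the product rule shows that the
Lipschitz function
\[
\tau\mapsto\int P_{t/2}\rho_\tau\,P_{t/2}\sigma_\tau\,dm
=\int\!\!\int p_t(F_\tau x,F_\tau y)\,\rho(x)\,\sigma(y)\,dm\,dm
\]
has derivative $Q(\rho_\tau,\sigma_\tau)$ for almost every $\tau$. We integrate
and use (\ref{riesz}). As $\rho$ and $\sigma$ are arbitrary, it follows that
for almost every $(x,y)$,
\begin{equation}
p_t(F_\tau x,F_\tau y)-p_t(x,y)=\int_0^\tau(\kappa\,p_t)(F_rx,F_ry)\,dr .
\end{equation}
Put $\gamma(x)=\int|\kappa(x,y)|\,d\nu_{t,x}(y)$, so that $\|\gamma\|_2\le C$.
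Since $J_r\le C$, we have
$e_{t,\tau}\le C\int_0^\tau\gamma\circ F_r\,dr$ and
$\|\gamma\circ F_r\|_2\le C$. This proves the lemma.
\end{proof}

For a bounded Borel map $f:X\to\R^k$, put
\[
\Cov_tf=P_t(f\otimes f)-P_tf\otimes P_tf .
\]
If $u\in\cT^k$ then by the \emph{bounds of $u$} we mean upper bounds for
$\Lip(u)$ and for the $L^\infty$ and $W^{1,2}$ norms of $u$ and $\Delta u$. By
(d), they control the $W^{1,2}$ norm of $G(u)$. We choose a Borel
representative of $G(u)$ with $0\le G(u)\le\Lip(u)^2I$ everywhere.

By locality and the density of $\cT$, the set $D_k$ is covered up to a null set
by countably many sets $\{\det G(u)>0\}$ with $u\in\cT^k$.

\begin{lemma}\label{moments}
Let $u\in\cT^k$ and put $G=G(u)$. There is a constant $C$, depending only on
$K$, $k$ and the bounds of $u$, such that for $t\le1$,
\begin{gather}
|P_tu-u|\le Ct,\qquad \int|u-u(x)|^4\,d\nu_{t,x}\le Ct^2
\quad\text{for every }x, \label{pointwise}\\
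\int|G(y)-G(x)|^2\,d\mu_t\le Ct,\qquad
\Big\|\frac{\Cov_tu}{2t}-G\Big\|_2\le C\sqrt t . \label{integral}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality holds because $\Delta u$ is bounded. For the second, apply
(\ref{poincare}) to $u_i-u_i(x)$ and then to its square. The third follows from
\[
\int(f(y)-f(x))^2\,d\mu_t=2\int f\,(f-P_tf)\,dm\le2t\,\|\nabla f\|_2^2 .
\]
For $v\in\cT$, the spectral theorem gives
$\|P_tv-v-t\Delta v\|_2\le t^{3/2}\|\nabla\Delta v\|_2$. Applying this to $u_i$
and to $u_iu_j$, and using
$\Delta(u_iu_j)=2G_{ij}+u_i\Delta u_j+u_j\Delta u_i$, gives the fourth
inequality.
\end{proof}

We now give a criterion for membership in $D_k$ that involves no derivatives.
Fix $k\ge1$. For a bounded Borel map $f:X\to\R^k$, put
\begin{equation}\label{Theta}
\Theta_tf=\Tr\Cov_t(P_tf)-\Big(k-\frac12\Big)\,
P_t\big(\|\Cov_tf\|_{\mathrm{op}}\big).
\end{equation}

\begin{lemma}\label{detect}
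1. If $t$ is small enough, depending on $K$ and $k$, then
$\Theta_tf\le2P_t1_{D_k}$ everywhere, for all $f$ with $|f|\le1$.\\
2. There is a $c_k>0$ with the following property. For almost every $x\in D_k$
and all sufficiently small $t$ of the form $2^{-j}$, there is an $f$ with
$|f|\le1$ and $\Theta_tf(x)\ge c_k$.
\end{lemma}

\begin{proof}
By (\ref{reverse}), $a(t)\,G(P_tf)\le\Cov_tf$. The matrix $G(P_tf)$ has rank at
most $k-1$ almost everywhere outside $D_k$. Hence (\ref{poincare}) gives
\[
\Tr\Cov_t(P_tf)\le e^{-2Kt}\,
P_t\big((k-1+1_{D_k})\,\|\Cov_tf\|_{\mathrm{op}}\big).
\]
As $\|\Cov_tf\|_{\mathrm{op}}\le1$, this proves part 1.

For part 2, take $u\in\cT^k$ and let $t\to0$ through the numbers $2^{-j}$. The
errors in (\ref{integral}) are summable. So for almost every $x$,
\[
\frac{\Cov_tu(x)}{2t}\to G(x),\quad \int|G-G(x)|^2\,d\nu_{t,x}\to0,\quad
\int\Big|\frac{\Cov_tu}{2t}-G\Big|\,d\nu_{t,x}\to0 .
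\]
Fix such a point with $\det G(x)>0$, and put
\[
w=(2t)^{-\frac12}\,G(x)^{-\frac12}\,(u-u(x)).
\]
Then $\Cov_tw(x)\to I$ and $\int|\Cov_tw-I|\,d\nu_{t,x}\to0$. By
(\ref{pointwise}), $P_tw-w\to0$ uniformly. It follows that
$\Theta_tw(x)\to\frac12$.

It remains to truncate $w$. With respect to $\nu_{2t,x}$, the second moment of
$w$ tends to $2k$, its fourth moment stays bounded, and $2t\,G(w)-I$ tends to
zero in $L^2$. Apply (\ref{poincare}) to $|w|^2$, using
$|\nabla|w|^2|^2\le4|w|^2\|G(w)\|_{\mathrm{op}}$. We obtain a bound that is
independent of $u$ and $x$:
\[
\limsup_{t\to0}\int|w|^4\,d\nu_{2t,x}\le4k^2+16k .
\]
Let $w_L$ be the composition of $w$ with the nearest-point projection onto the
ball of radius $L$ in $\R^k$. Then $|w-w_L|\le|w|^2/L$. Each of the two terms
in (\ref{Theta}), evaluated at $x$, is a constant times the square of a
seminorm of $f$ that is dominated by the $L^2(\nu_{2t,x})$ norm. Hence there is
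an $L=L(k)$ such that $\Theta_tw_L(x)\ge\frac14$ for small $t$. We take
$f=w_L/L$ and $c_k=1/(4L^2)$.
\end{proof}

We can now prove the theorem. Put $E=X\setminus D_k$. It is enough to show that
either $E$ or $D_k$ is null.

Let $F_\tau$ be the flow of $\nabla h$, with $h\in\cT$. We claim that it
preserves $E$. For $t,\tau\in(0,1]$ and bounded Borel $f$, the number
$P_t(f\circ F_\tau)(x)$ is within $e_{t,\tau}(x)\sup|f|$ of
\[
\int f(F_\tau y)\,p_t(F_\tau x,F_\tau y)\,dm(y)=P_t(fJ_\tau)(F_\tau x).
\]
As $|J_\tau-1|\le C\tau$, we obtain
\[
|P_t(f\circ F_\tau)-(P_tf)\circ F_\tau|\le(e_{t,\tau}+C\tau)\sup|f| .
\]
Apply this first to the inner and then to the outer occurrences of $P_t$ in
(\ref{Theta}). For all $f$ with $|f|\le1$, and at every point,
\begin{equation}\label{transfer}
|\Theta_t(f\circ F_\tau)-(\Theta_tf)\circ F_\tau|
\le C\,(e_{t,\tau}+P_te_{t,\tau}+\tau).
\end{equation}

Let $t\to0$ through a subsequence of $\{2^{-j}\}$ along which
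$P_t1_{D_k}\to0$ almost everywhere on $E$. For almost every
$x\in E\cap F_\tau^{-1}(D_k)$ we can apply Lemma \ref{detect}.2 at $F_\tau x$,
obtaining a map $f$, and then apply Lemma \ref{detect}.1 to $f\circ F_\tau$ at
$x$. From (\ref{transfer}),
\[
c_k\le C\tau+C\liminf_{t\to0}\,(e_{t,\tau}+P_te_{t,\tau})(x).
\]
For small $\tau$, Fatou's lemma and Lemma \ref{kernel} now give
\begin{equation}\label{quadratic}
m\big(E\cap F_\tau^{-1}(D_k)\big)\le C\tau^2 .
\end{equation}
Divide $[0,\tau]$ into $N$ equal steps. A trajectory that starts in $E$ and
ends in $D_k$ must do so in one of the steps. Hence the left-hand side of
(\ref{quadratic}) is at most $CN(\tau/N)^2$ for every $N$, and so it vanishes.
The same applies to $-h$. Thus $1_E\circ F_\tau=1_E$ almost everywhere, as
claimed.

Let $f$ be Lipschitz with bounded support. By the claim,
\begin{equation}\label{invariance}
\int_E(f\circ F_\tau-f)\,dm=\int_Ef\,(J_\tau-1)\,dm .
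\end{equation}
The same identity with $X$ in place of $E$ shows that the bounded functions
$(J_\tau-1)/\tau$ converge weak-$*$ to $-\Delta h$ as $\tau\to0$. Dividing
(\ref{invariance}) by $\tau$ and passing to the limit gives
\[
\int_E\langle\nabla h,\nabla f\rangle\,dm=-\int_Ef\,\Delta h\,dm .
\]
This extends to $f\in W^{1,2}$. For $f,h\in\cT$ it implies that
$\int_EP_sf\,P_{t-s}h\,dm$ is independent of $s$. Hence $P_t$ commutes with
multiplication by $1_E$, and so $P_t1_E=1_E$ almost everywhere. The function
$P_t1_E$ is continuous, $m$ has full support and $X$ is connected. Therefore
$1_E$ is almost everywhere constant. This proves the theorem.

\section{Proof of Theorem \ref{theorem2}}\label{S3}

For part 1, we may assume by density that $\eta$ is Lipschitz with bounded
support. Given $\epsilon>0$, cover almost all of $X$ by disjoint Borel sets
$B_1,B_2,\ldots$ of positive measure and diameter at most $\epsilon$. Choose
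$x_i\in B_i$ and put
\[
d_i=\min(d(x_i,\cdot),\delta),\qquad w_i=P_s1_{B_i}.
\]
By (\ref{harnack}), $w_i>0$ for $s>0$. For the moment we use only finitely many
indices $i$. By (\ref{reverse}), the matrix with entries
$a(s)\,\langle\nabla w_i,\nabla w_j\rangle/\sqrt{w_iw_j}$ is almost everywhere
bounded above by the identity. Its rank is at most $n$. Taking the trace gives
\begin{equation}\label{fisher}
\sum_i\frac{|\nabla w_i|^2}{w_i}\le\frac{n}{a(s)} .
\end{equation}
Put $V(s)=\sum_i\int d_i^2\,\eta^2\,w_i\,dm$. Using (\ref{fisher}) and the
Cauchy-Schwarz inequality,
\begin{align*}
V'(s)&=-\sum_i\int\langle\nabla(d_i^2\eta^2),\nabla w_i\rangle\,dm
\le2\int\big(|\eta|+\delta|\nabla\eta|\big)\sum_id_i\,|\eta|\,|\nabla w_i|\,dm\\
&\le2\,\Big(\frac{n\,V(s)}{a(s)}\Big)^{\frac12}
\big(\|\eta\|_2+\delta\|\nabla\eta\|_2\big).
\end{align*}
As $V(0)\le\epsilon^2\|\eta\|_2^2$, integration gives
\[
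V(t)^{\frac12}\le\epsilon\|\eta\|_2
+\sqrt n\;\ell(t)\,\big(\|\eta\|_2+\delta\|\nabla\eta\|_2\big).
\]
We now include all indices $i$ and then take $\epsilon\to0$. By the symmetry of
$\mu_t$, this proves part 1.

For part 2, and for later use, we compare the distance with the increments of a
map $u\in\cT^k$. Fix $c>0$, and put $G=G(u)$ and $A=\{\det G>c\}$. In the rest
of this section, $C$ depends only on $K$, $k$, $c$ and the bounds of $u$. We
have $m(A)\le C$, and $|G^{-1}|\le C$ on $A$. For $x\in A$ and $\xi\in\R^k$,
put $|\xi|_x=|G(x)^{-1/2}\xi|$. For $j\ge1$, put
\[
\lambda_j=2^{-j},\qquad t_j=\lambda_j^{14},\qquad\delta_j=\lambda_j^6
\]
and
\begin{equation}
R_j(x,y)=\frac{\min(d(x,y),\delta_j)}{\sqrt{2t_j}},\qquad
U_j(x,y)=\frac{\min(|u(y)-u(x)|_x,\delta_j)}{\sqrt{2t_j}} .
\end{equation}

\begin{lemma}\label{compare}
There are functions $\beta_j\ge0$ on $A$ with
$\|\beta_j\|_{L^2(A)}\le C\lambda_j$ such that for all $x\in A$ and $y\in X$,
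\begin{equation}\label{UR}
U_j(x,y)\le R_j(x,y)+\beta_j(x),\qquad
\Big|\int U_j(x,\cdot)^2\,d\nu_{t_j,x}-k\Big|\le\beta_j(x).
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$. The first inequality is obtained by smoothing with the
heat flow; compare \cite{ABT}. Put $s=\lambda^8$ and
$\omega(x)=\int|G-G(x)|\,d\nu_{s,x}$. By (\ref{integral}),
$\|\omega\|_2\le C\lambda^4$. Fix $x\in A$ and a unit vector $\xi\in\R^k$, and
put $v=\xi\cdot G(x)^{-1/2}u$. Then $|\nabla v|^2\le1+C|G-G(x)|$ almost
everywhere. By (b), the function $P_s|G-G(x)|$ has Lipschitz constant at most
$C/\sqrt s$. Hence (\ref{gradient}) gives
\[
\lip P_sv\le1+C\big(s+\omega(x)+\delta/\sqrt s\big)
\quad\text{on }B_{2\delta}(x).
\]
Suppose that $d(x,y)<\delta$. We integrate along almost minimizing curves from
$x$ to $y$, use $|P_sv-v|\le Cs$, and maximize over $\xi$. The result is
\[
|u(y)-u(x)|_x\le d(x,y)+C\big(\lambda^8+\lambda^6\omega(x)\big).
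\]
Thus $U\le R+C(\lambda+\omega(x)/\lambda)$. If $d(x,y)\ge\delta$ then $U\le R$
trivially.

Next, by the fourth moment bound in (\ref{pointwise}), removing the truncation
from $U$ changes $\int U^2\,d\nu_{t,x}$ by at most $Ct/\delta^2=C\lambda^2$.
Without the truncation, the integral is within $Ct$ of
$\Tr(G(x)^{-1}\Cov_tu(x))/2t$. In view of (\ref{integral}), we can take
\[
\beta=C\Big(\lambda+\frac\omega\lambda+\Big|\frac{\Cov_tu}{2t}-G\Big|\Big).
\qedhere
\]
\end{proof}

The norms of the $\beta_j$ are summable, so $\beta_j\to0$ almost everywhere on
$A$. From (\ref{UR}),
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\int R_j(x,\cdot)^2\,d\nu_{t_j,x}\ge k
\end{equation}
for almost every $x\in A$. If $k\le\dim(X)$ then by Theorem \ref{theorem1},
countably many such sets $A$ cover almost all of $X$. So (\ref{liminf}) holds
almost everywhere. As $\delta_j\le\delta$ for large $j$, Fatou's lemma proves
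part 2.

If $m(X)=1$ and $\dim(X)\le n$ then we can take $\eta=1$ and $\delta\to\infty$
in (\ref{upper}), obtaining
\begin{equation}\label{global}
\int d(x,y)^2\,d\mu_t\le n\,\ell(t)^2 .
\end{equation}
If also $K>0$ then $a(t)\to\infty$ as $t\to\infty$. By (b), $P_tf$ then tends
pointwise to $\int f\,dm$ for bounded $f$. Hence $\mu_t\to m\otimes m$ weakly.
Since
\[
\ell(\infty)=\frac1{\sqrt K}\int_0^\infty\frac{ds}{\sqrt{e^{2s}-1}}
=\frac\pi{2\sqrt K},
\]
part 3 follows from (\ref{global}).

\section{Proof of Theorem \ref{theorem3}}\label{S4}

We begin with absolute continuity, using Malliavin's integration by parts. Let
$u\in\cT^k$ and let $G^*$ be the adjugate matrix of $G=G(u)$. Let $\eta\ge0$ be
Lipschitz with bounded support. For $\Psi\in C_c^\infty(\R^k)$, the chain rule
gives
\begin{align*}
\int(\partial_i\Psi)(u)\,\eta\det G\,dm
&=\sum_j\int\eta\,G^*_{ij}\,\langle\nabla(\Psi\circ u),\nabla u_j\rangle\,dm\\
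&=-\sum_j\int\Psi(u)\,\big(\langle\nabla(\eta G^*_{ij}),\nabla u_j\rangle
+\eta\,G^*_{ij}\,\Delta u_j\big)\,dm .
\end{align*}
This is at most $C\sup|\Psi|$ in absolute value. So the distributional
derivatives of the finite measure $u_*(\eta\det G\;m)$ are finite measures, and
it has a density of bounded variation. Thus
\begin{equation}\label{ac}
u_*\big(m|_{\{\det G>0\}}\big)\ll\cL^k .
\end{equation}
As $u$ is Lipschitz, Theorem \ref{theorem1} implies that $m\ll\cH^k$ for every
finite $k\le\dim(X)$. This proves part 2 of the theorem.

Now suppose that $\dim(X)=n<\infty$. If $n=0$ then all Lipschitz functions are
constant, by (\ref{gradient}), and $X$ is a point. So assume that $n\ge1$. We
use the notation of Lemma \ref{compare} with $k=n$, and the same convention
about $C$.

The constant in (\ref{upper}) matches the one in (\ref{UR}), and this forces
$R_j$ and $U_j$ to be close. Put $\eta=\max(\det G-c,0)$. It is bounded, lies
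in $W^{1,2}$ and vanishes outside $A$. By Theorem \ref{theorem2}.1,
\[
\int\eta(x)^2R_j^2\,d\mu_{t_j}\le n\,\|\eta\|_2^2+C\lambda_j .
\]
Since $0\le U_j\le R_j+\beta_j$, we have
$(R_j+\beta_j-U_j)^2\le(R_j+\beta_j)^2-U_j^2$. Integrating this against
$\eta(x)^2\,d\mu_{t_j}$ and using Lemma \ref{compare} gives
\begin{equation}\label{excess}
\int\eta(x)^2\,(R_j-U_j)^2\,d\mu_{t_j}\le C\lambda_j .
\end{equation}

For $J\ge1$, let $A_J(u)$ be the set of points $x$ with $\det G(x)>2c$ such
that for all $j\ge J$,
\begin{equation}\label{good}
\int(R_j-U_j)^2(x,\cdot)\,d\nu_{t_j,x}\le\lambda_j^{\frac12},\qquad
\int R_j(x,\cdot)^2\,d\nu_{t_j,x}\le6n .
\end{equation}
Where $\beta_j(x)\le1$, the second inequality follows from the first and
(\ref{UR}). Hence (\ref{excess}), Lemma \ref{compare} and Chebyshev's
inequality give
\begin{equation}\label{bad}
m\big(\{\det G>2c\}\setminus A_J(u)\big)\le C\,2^{-J/2}.
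\end{equation}
Condition (\ref{good}) says that $u$ almost preserves the distance from $x$ to
most nearby points. The Harnack inequality improves this to a statement about
all nearby points of $A_J(u)$.

\begin{lemma}\label{chart}
For each $\epsilon>0$ there is an $r_0>0$, depending only on $\epsilon$, $J$,
$K$, $n$, $c$ and the bounds of $u$, such that if $x,y\in A_J(u)$ and
$d(x,y)<r_0$ then
\begin{equation}
\big|\,|u(y)-u(x)|_x-d(x,y)\,\big|\le\epsilon\,d(x,y).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\epsilon<1$ and that $r=d(x,y)$ is positive. Choose $j$ so
that
\[
2^{-7}\epsilon r<\sqrt{2t_j}\le\epsilon r .
\]
As $r\to0$, we have $j\to\infty$ and $r/\delta_j\to0$. Let $B$ be the open ball
of radius $\sqrt{24nt_j}$ around $y$. For small $r$, the second inequality of
(\ref{good}) at $y$ gives $\nu_{t_j,y}(B)\ge\frac12$. From (\ref{harnack}),
\[
\nu_{t_j,x}(B)\ge\tfrac14\,e^{-C/\epsilon^2}.
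\]
For small $r$, this is greater than $\lambda_j^{1/2}$. By the first inequality
of (\ref{good}) at $x$, there is then a point $z\in B$ with
$|R_j(x,z)-U_j(x,z)|\le1$. Both $d(x,z)$ and $|u(z)-u(x)|_x$ are at most $Cr$,
so the truncation at $\delta_j$ has no effect. Thus
\[
\big|\,|u(z)-u(x)|_x-d(x,z)\,\big|\le\epsilon r .
\]
As $d(y,z)\le C\epsilon r$, replacing $z$ by $y$ changes the left-hand side by
at most $C\epsilon r$. The lemma follows after adjusting $\epsilon$.
\end{proof}

Divide $A_J(u)$ into countably many Borel sets of small diameter on which $G$
has small oscillation. On such a set $S$, Lemma \ref{chart} shows that
$v=G(x_0)^{-1/2}u$ is $(1+\epsilon)$-biLipschitz, where $x_0$ is any point of
$S$. By Theorem \ref{theorem1} and (\ref{bad}), countably many choices of $u$,
$c$ and $J$ cover almost all of $X$. This proves part 1.a. Let $Y$ be the union
of these sets, for one value of $\epsilon$. Then $\cH^n|_Y$ is $\sigma$-finite
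and $m\ll\cH^n|_Y$. After discarding the set where the density vanishes, we
obtain part 1.b.

Let $S$ and $v$ be as above, and write $v_*(m|_S)=\theta_S\,\cL^n$. For almost
every $x\in S$, the point $v(x)$ is a Lebesgue point of $\theta_S$, and
$\theta_S(v(x))$ agrees with $\theta(x)$ up to a factor of $(1+\epsilon)^n$. The
density theorem \cite[2.10.19(4)]{Federer}, which holds in any metric space,
gives
\[
m(B_r(x)\setminus S)=o(r^n)
\]
for $\cH^n$-almost every $x\in S$, and hence for $m$-almost every $x\in S$.
Pointed measured Gromov convergence can be tested by integrating compactly
supported continuous functions of the mutual distances between the basepoint
and finitely many other points \cite[Section 3]{GMS}. At a point $x$ as above,
the upper and lower limits of such an integral for the rescaled spaces differ
from its Euclidean value by an amount that tends to zero with $\epsilon$. Almost
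every $x$ has this property for each $\epsilon\in\{1,\frac12,\frac13,\ldots\}$.
This proves part 1.c.

\section{Proof of Theorem \ref{theorem4}}\label{S5}

Suppose that $\RCD(K,\infty)$ spaces $X_i$ with $\dim(X_i)\le n$ converge to
$X$. We use the following facts from \cite[Sections 3 and 7]{GMS}. The limit is
an $\RCD(K,\infty)$ space. All of the spaces can be isometrically embedded in a
complete separable space $Z$, so that $m_i\to m$ against bounded continuous
functions with bounded support. If $x_i\in X_i$ converges to $x\in X$ then the
heat kernel measures $\nu^i_{t,x_i}$ converge weakly to $\nu_{t,x}$.

Choose a Lipschitz function $\eta$ on $Z$, with bounded support, that is not
identically zero on $X$. By these facts, the left-hand side of (\ref{upper})
for $X_i$ converges to that for $X$. Also
$\|\eta\|_{L^2(m_i)}\to\|\eta\|_{L^2(m)}$ and
$\|\nabla\eta\|_{L^2(m_i)}\le C$. Taking $i\to\infty$ and then applying
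(\ref{lower}) on $X$, we obtain
\[
\dim(X)\,\|\eta\|_2^2\le n\,\big(\|\eta\|_2+C\delta\big)^2 .
\]
As $\delta$ is arbitrary, this proves part 1.

For part 2, note that a Gromov-Prokhorov convergent sequence also converges in
the pointed sense, for suitable basepoints. By part 1 and the lower
semicontinuity of $\int\!\!\int d^2\,dm\,dm$, the set in question is closed. By
\cite[Proposition 7.1]{GPW}, it is precompact if two conditions hold. The first
is that the distributions of $d$ under $m\otimes m$ are tight, which is clear.
The second is that for each $\epsilon>0$ there is a $b>0$, uniform in $X$, such
that $m(B_\epsilon(x))\ge b$ for all $x$ outside a set of measure at most
$\epsilon$.

Choose $t$ and $L$ so that $n\,\ell(t)^2\le\epsilon^3/4$ and
$D^2/L^2\le\epsilon/4$. By (\ref{global}) and Chebyshev's inequality, for all
$x$ outside a set of measure at most $\epsilon$ we have
\[
\nu_{t,x}(B_\epsilon(x))\ge\tfrac12,\qquad m(B_L(x))\ge\tfrac12 .
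\]
For such $x$, (\ref{harnack}) gives
\begin{equation}
m(B_\epsilon(x))=\int_X\nu_{t,y}(B_\epsilon(x))\,dm(y)
\ge\tfrac18\,e^{-L^2/a(t)} .
\end{equation}
This verifies the second condition. The statement about $K>0$ follows from
Theorem \ref{theorem2}.3.

\section{Proof of Theorem \ref{theorem5}}\label{S6}

Let $\Gamma$ be the group in question. We may assume that $n=\dim(X)\ge1$.
Balls of a given radius centered on an orbit all have the same positive mass,
so bounded subsets of orbits are totally bounded. By the Arzel\`a-Ascoli
theorem, $\Gamma$ is locally compact. As in \cite{CC}, we rule out small
subgroups. If $\Gamma$ is not a Lie group then by the Gleason-Yamabe theorem
\cite{MZ}, it has nontrivial compact subgroups $H_i$ that converge to the
identity.

Choose $u\in\cT^n$, $c>0$ and a compact set $S$ of positive measure on which
$\det G(u)>3c$. Let $u^i$ be the average of $u$ over $H_i$. The group $\Gamma$
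acts isometrically and strongly continuously on $W^{1,2}$, and commutes with
$\Delta$. Hence $u^i\in\cT^n$ has the same bounds as $u$, and $u^i\to u$ in
$W^{1,2}$. For large $i$ we therefore have $\det G(u^i)>2c$ on at least half of
$S$. By (\ref{bad}), there is a $J$, independent of $i$, such that
$S\cap A_J(u^i)$ has positive measure for all large $i$.

Let $r_0$ be given by Lemma \ref{chart} with $\epsilon=\frac12$. It is also
independent of $i$. Fix $i$ so large that every element of $H_i$ moves the
points of $S$ by less than $r_0$, and take $\psi\in H_i$. Since
$u^i\circ\psi=u^i$ and $\psi$ preserves the heat kernel, the set $A_J(u^i)$ is
$\psi$-invariant up to a null set. Lemma \ref{chart}, applied to $x$ and
$\psi(x)$, shows that $\psi$ fixes almost every point of $S\cap A_J(u^i)$.

We finish as in \cite{GS,Sosa}. Let $m_0$ be the normalized restriction of $m$
to $S\cap A_J(u^i)$. Let $m_1$ be the normalized restriction of $m$ to any ball
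centered at a fixed point of $\psi$. Both measures are $\psi$-invariant. By
Rajala-Sturm \cite{RS}, the optimal coupling from $m_0$ to $m_1$ for the cost
$d^2$ is unique and is given by a map $T$. Uniqueness gives
$\psi\circ T=T\circ\psi=T$, $m_0$-almost everywhere. Hence $\psi$ fixes almost
every point of the ball. As the radius is arbitrary and $m$ has full support,
$\psi$ is the identity. So $H_i$ is trivial, which is a contradiction.

\section{Remarks}\label{S7}

\noindent
1. Even a two-dimensional $\RCD(K,\infty)$ space can lie outside the theory
with finite $N$. On $(0,\infty)\times S^1$, take
\[
g=dr^2+e^{2/r}\,dy^2,\qquad\phi=e^{-1/r^3}.
\]
The eigenvalues of $\BE$ are $12r^{-5}-r^{-4}-2r^{-3}$ and
$3r^{-6}-r^{-4}-2r^{-3}$, which are bounded below. The regions
$\{r\ge\epsilon\}$ are convex. So their limit, the metric completion, is an
$\RCD(K,\infty)$ space of dimension two. The completion adds a circle at $r=0$,
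on which two points at a small angle $s$ have distance comparable to
$1/\ln(1/s)$. Hence the space has infinite Hausdorff dimension and is not
locally doubling. This is a variant of the examples of Pan-Wei \cite{PW}.
\medskip

\noindent
2. The product of the circles of radii $2^{-i}$, $i\ge1$, with the $\ell^2$
metric and Haar measure, is a compact $\RCD(0,\infty)$ space of infinite
dimension. So both cases of Theorem \ref{theorem3} occur, and the hypothesis of
Theorem \ref{theorem5} cannot be dropped. Rectifiability cannot be improved to
a manifold structure on an open set, even for limits of Riemannian manifolds of
a fixed dimension \cite{HNW}.
\medskip

\noindent
3. Theorem \ref{theorem3} shows that $\dim(X)$ is the least Hausdorff dimension
of a set of positive measure. It therefore depends only on the biLipschitz
class of $d$ and the null sets of $m$. One of the two inequalities here has a
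counterpart on general metric measure spaces \cite{ES}.
\medskip

\noindent
4. Inequality (\ref{fisher}) can be regarded as the substitute for the
Bishop-Gromov inequality. On a closed weighted $n$-manifold with total mass one
and $\BE\ge0$, it implies that
\[
-\int\!\!\int p_t\ln p_t\;dm\,dm\;-\;\frac n2\,\ln t
\]
is nonincreasing in $t$. The first term is an averaged logarithm of the volume
occupied by the heat kernel, and $n$ is the dimension of the manifold, whatever
the weight.
\medskip

\noindent
5. For $N<\infty$, the arguments above give proofs of rectifiability and of
constancy of the dimension that do not use the splitting theorem. They do use
the linearity of the heat flow, and say nothing about $\CD(K,\infty)$ spaces of
Finsler type.

\end{document}
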